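# An asymptotic Kirillov formula for the unitary dual of a reductive Lie group

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Kirillov's character formula fails, in general, for non-tempered unitary representations of a reductive group. We prove that it holds asymptotically at the identity for every irreducible unitary representation. Neither the relative error nor the range of validity depends on the representation.

We begin with the case in which the formula is exact. Let $G$ be the group of real points of a connected reductive algebraic group, and $\mathfrak g_{\mathbb R}$ its Lie algebra. The character $\Theta_\pi$ of an irreducible representation $\pi$ determines a function $\theta_\pi=(\det\exp_*)^{1/2}\exp^*\Theta_\pi$ on $\mathfrak g_{\mathbb R}$. Each coadjoint orbit $\Omega\subset i\mathfrak g_{\mathbb R}^*$ carries a Liouville measure $\beta_\Omega$. By an *orbit cycle* we mean a measure $m=\sum n_i\beta_{\Omega_i}$, where the $n_i$ are positive integers and the real orbits $\Omega_i$ lie in a single complex orbit. For tempered $\pi$, Rossmann [R1, R2] proved that there is an orbit cycle $m$ with
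$$\theta_\pi(x)=\widehat m(x)=\int e^{\langle\xi,x\rangle}\,dm(\xi).\tag{1.1}$$
This is the formula proposed by Kirillov [Ki]. It already fails for the complementary series of $SL(2,\mathbb R)$, where $\theta_\pi$ grows exponentially.

To measure the failure, let $D$ be the Weyl discriminant and $|x|$ the size of the eigenvalues of $x$, and put
$$N(\theta,r)=\sup\{\,|D(x)|^{1/2}|\theta(x)|\ :\ x\text{ regular semisimple},\ |x|\le r\,\}.\tag{1.2}$$
Let $\ell$ be the semisimple rank. Our main result provides constants $C,\delta_0>0$, depending only on $G$, with the following property. For every $\delta\in(0,\delta_0]$ and every irreducible unitary $\pi$, there is an orbit cycle $m$ such that
$$N(\theta_\pi-\widehat m,\,r)\ \le\ C\,\delta^{1/(\ell+1)}\,N(\theta_\pi,r)\qquad\text{for all }0<r\le\delta.\tag{1.3}$$
The cycle is constructed explicitly, and no classification of the unitary dual is needed. The cycle depends on $\delta$, and we do not claim that the exponent is optimal.

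One consequence is a description of all semiclassical limits. Suppose the $\pi_j$ are irreducible and unitary, $h_j\to0$, and the infinitesimal characters are $O(1/h_j)$. After normalization and passage to a subsequence,
$$c_j\,\theta_{\pi_j}(h_jx)\ \longrightarrow\ \sum a_i\,\widehat\beta_{\Omega_i}(x)\ \neq\ 0,\qquad a_i>0,\tag{1.4}$$
with real orbits $\Omega_i$ in a single complex orbit.

Section 2 fixes notation. Section 3 opens with a discussion of earlier work and then states the results. In §4 we show that the leading term of the Barbasch–Vogan expansion approximates the character uniformly in the representation. Sections 5 and 6 carry estimates from a Levi subgroup to $G$, and §7 combines them, one scale of the infinitesimal character at a time.

## 2. Characters and orbits

We write $G_{\mathbb C}$ for the complex group, $\mathfrak g$ for its Lie algebra, and $K\subset G$ for a maximal compact subgroup. Fix a Cartan subgroup $H$, stable under the Cartan involution, with complexified Lie algebra $\mathfrak h$, root system $\Phi$ and Weyl group $W$. Let $n$ be the number of positive roots.

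The symbols $\lesssim$ and $\asymp$ refer to constants depending only on $G$. All auxiliary choices below (Cartan subgroups, Levi subgroups, systems of positive roots) range over finite sets up to conjugacy.

Choose an inner product on the real span of the weight lattice, invariant under $W$ and the Galois action. It gives Hermitian norms on $\mathfrak h^*$ and $\mathfrak h$. For $x\in\mathfrak g$, the number $|x|$ is the norm of a conjugate in $\mathfrak h$ of the semisimple part of $x$. The Liouville measure of an orbit of dimension $2k$ with symplectic form $\sigma$ is $|\sigma^k|/((2\pi)^kk!)$. It is a tempered measure on $i\mathfrak g_{\mathbb R}^*$.

Choose representatives of the conjugacy classes of real Cartan subalgebras, and identify their complexifications with $\mathfrak h$ by elements of $G_{\mathbb C}$. The components $E$ of their regular sets will be called *chambers*. Each chamber is an open cone in a real form $\mathfrak h_E$ of $\mathfrak h$.

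By Harish-Chandra [HC2], an invariant eigendistribution $\theta$ is a locally integrable function, and $|D|^{-1/2}$ is locally integrable. On each chamber $E$, the product of $\theta$ with the positive roots is an exponential polynomial $u_E$. We call the $u_E$ the *numerators* of $\theta$, and set
$$\|\theta\|_R=\max_E\ \sup\{\,|u_E(x)|:x\in\mathfrak h,\ |x|\le1/R\,\}.\tag{2.1}$$
Here $x$ is complex, whereas in (1.2) it is real. The matching conditions [HC2; Va, Part I] have the following standard consequence.

**(2.2)** *Let $\theta\ne0$ be an invariant eigendistribution. Among the Cartan subalgebras on which $\theta$ is not identically zero, take one whose compact part has maximal dimension. The numerators on its chambers agree up to sign.*

Say that $\theta$ has *frequency at most $R$* if each numerator is a sum of at most $2|W|$ terms $p(x)e^{\langle\kappa,x\rangle}$, with $\deg p\le n$ and $|\kappa|\le R$.

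**2.3 Lemma.** *Let $u$ be such a sum, with $R\lesssim1$. Its supremum over a fixed ball in $\mathfrak h$ is at most a constant times its supremum over a fixed nonempty bounded open subset of $\mathfrak h_E$. Consequently, if $\theta$ has frequency $\lesssim R$ and $R'\asymp R$, then*
$$N(\theta,1/R')\asymp\|\theta\|_{R'}\asymp\|\theta\|_R .$$

*Proof.* In each real coordinate on $\mathfrak h_E$, the function $u$ satisfies a monic differential equation of fixed order with bounded constant coefficients. A solution of such a system is determined by finitely many derivatives at a point. It depends continuously on these derivatives and on the coefficients, and a nonzero solution cannot vanish on a real open set. The first assertion follows by compactness, and the second by rescaling. ∎

Let $\pi$ be an irreducible admissible representation, of Gelfand–Kirillov dimension $d=d(\pi)$. By Barbasch–Vogan [BV] and Schmid–Vilonen [SV2],
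$$\lim_{t\to0^+}t^d\,\theta_\pi(tx)=\widehat w_\pi(x),\qquad w_\pi=\sum n_i\,\beta_{\mathcal O_i}.\tag{2.4}$$
The $\mathcal O_i$ are nilpotent orbits, and the $n_i$ are the multiplicities in the associated cycle of $\pi$. The $\mathcal O_i$ lie in one complex orbit [V1], so $w_\pi$ is an orbit cycle, the *wave front cycle*. We put $e(\pi)=\sum n_i$.

A *twisted character* is a function $e^\omega\theta_\pi$, where $\pi$ is irreducible and $\omega\in\mathfrak g^*$ vanishes on $[\mathfrak g,\mathfrak g]$. Its infinitesimal character is that of $\pi$ shifted by $\omega$. Its invariants $d$, $e$ and $w$ are those of $\pi$.

Finally, $\pi$ is the Langlands quotient of a standard representation attached to some Cartan subgroup, which we take to be $H$. The differential of the Langlands parameter is an element $\lambda\in\mathfrak h^*$ representing the infinitesimal character. Write
$$\lambda=\lambda^0+\nu,\qquad\lambda^0\in i\mathfrak h_{\mathbb R}^*,\quad\nu\in\mathfrak h_{\mathbb R}^*.\tag{2.5}$$
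Then $\nu$ is the real part of the Langlands exponent. Matrix coefficients of a unitary representation are bounded, so $|\nu|\lesssim1$ when $\pi$ is unitary [Kn, Chapters VIII and XVI]. This is our only use of unitarity.

## 3. The asymptotic formula

Several substitutes for (1.1) are known beyond the tempered case. Rossmann [R3] and Schmid–Vilonen [SV1] express characters exactly as integrals over cycles which, for regular infinitesimal character, lie in complex coadjoint orbits. Harris–Oshima [HO1] make these cycles explicit for representations attached to semisimple orbits in the good range, and use them for asymptotic questions in [HO2]. The limit (2.4) involves real orbits, but it concerns one representation at a time and sees only nilpotent orbits. Nelson–Venkatesh [NV] study limits of the type (1.4) for tempered representations, by means of (1.1). As far as I know, no approximation by real orbits was previously available uniformly on the unitary dual.

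The orbits we use are those suggested by the orbit method [V2]: a semisimple element plus a nilpotent orbit of its centralizer. For $p$-adic groups, orbits of this shape occur in the expansions of Kim–Murnaghan [KM]. Theorem 3.2 below plays a role similar to that of DeBacker's theorem on the range of the local character expansion [De].

**3.1 Theorem.** *There is $\delta_0>0$ with the following property. For every irreducible admissible $\pi$ and every $0<\delta\le\delta_0$, there is an orbit cycle $m$ such that*
$$N(\theta_\pi-\widehat m,r)\lesssim\delta^{1/(\ell+1)}N(\theta_\pi,r)\qquad\text{for }0<r\le\frac{\delta}{1+|\nu|}.$$

For unitary $\pi$ this gives (1.3), after an adjustment of constants.

**3.2 Theorem.** *Let $\theta$ be a twisted character with infinitesimal character $\lambda$ and invariants $d,e,w$. Put $b=n-d$. The numerators of $\theta$ vanish at $0$ to order at least $b$, and for $R\ge1+|\lambda|$,*
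$$\|\theta\|_R\asymp e\,R^{-b},\qquad\|\theta-\widehat w\|_R\lesssim e\,(1+|\lambda|)\,R^{-b-1}.$$

**3.3 Corollary.** *Let $\pi_j$ be irreducible unitary representations, and let $h_j\to0^+$ with $h_j|\lambda_j|$ bounded. Along a subsequence, (1.4) holds in $L^1_{\rm loc}$, with $c_j=h_j^{d(\pi_j)}/e(\pi_j)$.*

We now describe the cycle in 3.1. A *Levi subgroup* will mean the group $M$ of real points of a Levi subgroup of $G_{\mathbb C}$ which is defined over $\mathbb R$ and contains $H$. It need not belong to a real parabolic subgroup. We use the notation of §2 for $M$ as well.

For $t\in i\mathfrak h_{\mathbb R}^*$, let $t_M$ be the average of $t$ over $W_M$. For $M'\subset M$, put
$$\gamma(M',M;t)=\min\{\,|\langle t_{M'},\alpha^\vee\rangle|:\alpha\in\Phi_M\setminus\Phi_{M'}\,\},$$
with the value $\infty$ if $M'=M$. When $M'\ne M$, take a root $\alpha$ attaining the minimum. The roots in the span of $\Phi_{M'}$, $\alpha$ and $\bar\alpha$ define a Levi subgroup $M''$, and
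$$M'\subsetneq M''\subset M,\qquad|t_{M'}-t_{M''}|\lesssim\gamma(M',M;t).\tag{3.4}$$

**3.5 Proposition.** *There is $\varepsilon_0\in(0,1)$ with the following property. Let $\pi$ be irreducible with parameter $\lambda$, let $L$ be a Levi subgroup, and let $s=s_L\in i\mathfrak h_{\mathbb R}^*$. Suppose that*
$$A\ge1+|\lambda-s|,\qquad0<\varepsilon\le\varepsilon_0,\qquad\gamma(L,G;s)\ge A/\varepsilon.$$
*Then there is an irreducible representation of $L$, with wave front cycle $\sum n_i\beta_{\mathcal O_i}$, such that the orbit cycle $m=\sum n_i\beta_{G\cdot(s+\mathcal O_i)}$ satisfies*
$$N(\theta_\pi-\widehat m,r)\lesssim\varepsilon\,N(\theta_\pi,r)\qquad\text{for }0<r\le\varepsilon/A.$$

The representation of $L$ is constructed in 6.1, and the proposition is proved in §7. Let us first see that it implies the main theorem.

*Proof of 3.1.* Start with $L=H$, $s=\lambda^0$ and $A=1+|\nu|$. If $\gamma(L,G;s)<A/\varepsilon$, enlarge $L$ by (3.4) and replace $s$ by $\lambda^0_L$. The condition $A\ge1+|\lambda-s|$ is restored on multiplying $A$ by $C_1/\varepsilon$, for a constant $C_1\ge1$.

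The process stops after at most $\ell$ steps, with $A\le(C_1/\varepsilon)^\ell(1+|\nu|)$. Now apply 3.5, with $\varepsilon$ defined by $\varepsilon^{\ell+1}=C_1^\ell\delta$. ∎

## 4. The case of nilpotent orbits

Let $V$ be the Harish-Chandra module of an irreducible representation $\pi$. Let $V(R)$ be the sum of its irreducible $\mathfrak k$-submodules whose highest weights have norm at most $R$.

**4.1 Lemma.** *For all $R\ge1$, $\ \dim V(R)\lesssim e(\pi)\,R^{d}$.*

We deduce 3.2 from the lemma, and then prove the lemma.

*Proof of 3.2.* Differentials of characters of $G$ form a cocompact subgroup of $(\mathfrak g/[\mathfrak g,\mathfrak g])^*$. We may therefore assume that the twist $\omega$ is bounded. Then $e^{\omega(x)}=1+O(|x|)$, so by 2.3 it suffices to treat $\theta=\theta_\pi$.

Fix a small Euclidean ball about $0$ in $\mathfrak g_{\mathbb R}$, and an integer $k$ with $2k>n$. Let $\mathcal B$ be the set of test functions supported in the ball with $C^{2k}$-norm at most 1. Put $\varphi_R(x)=R^{\dim G}\varphi(Rx)$. For $\theta$ of frequency at most $R$,
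$$R^n\|\theta\|_R\lesssim\sup_{\varphi\in\mathcal B}|\theta(\varphi_R)|.\tag{4.2}$$
To see this, rescale to $R=1$ and consider a sequence with $\|\theta_j\|_1=1$. By 2.3, the numerators converge locally uniformly along a subsequence, and the limits are not all zero. The $\theta_j$ then converge in $L^1_{\rm loc}$ to a function which is nonzero on our ball. So the right side of (4.2) cannot tend to zero.

Realize $\pi$ on a Hilbert subquotient of a principal series representation. Then $K$ acts unitarily, and $\|\pi(\exp x)\|\le\exp(C(1+|\lambda|)\|x\|)$, with $\|x\|$ the Euclidean norm. Let $R\ge1+|\lambda|$ and $\varphi\in\mathcal B$. We have $\theta_\pi(\varphi_R)=\operatorname{tr}\pi(f)$, where $f$ is supported within $O(1/R)$ of the identity. The derivatives of $f$ of order $j\le2k$ have $L^1$-norm $O(R^j)$.

Apply the $k$-th power of the Laplacian of $K$ to $f$. It follows that $\pi(f)$ has norm $\lesssim\min(1,(R/|\tau|)^{2k})$ on the $\mathfrak k$-isotypic subspace of highest weight $\tau$. By 4.1,
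$$|\theta_\pi(\varphi_R)|\lesssim\sum_{j\ge0}2^{-2kj}\dim V(2^jR)\lesssim eR^d.$$
Together with (4.2), this gives $\|\theta\|_R\lesssim eR^{-b}$. Letting $R\to\infty$ shows that the numerators vanish to order at least $b$.

By (2.4), their homogeneous terms of degree $b$ are the numerators of $\widehat w$. There are finitely many nilpotent orbits, and their measures are linearly independent, so $\|\widehat w\|_R\asymp eR^{-b}$. Cauchy's inequality gives $\|\theta\|_R\ge\|\widehat w\|_R$, which is the lower bound. The last estimate follows from the Schwarz lemma, applied to the numerators of $\theta-\widehat w$ on the ball of radius $1/(1+|\lambda|)$. ∎

The idea of bounding $K$-types by sections over the generic orbits of the associated variety is Vogan's [V1]. The removal of lower-dimensional components below is the familiar one from the Gabber–Kashiwara theory of pure modules.

*Proof of 4.1.* Let $\mathcal R=\bigoplus U_j(\mathfrak g)\hbar^j$ be the Rees algebra. A *lattice* is a nonzero, finitely generated, graded, $K$-stable $\mathcal R$-submodule $\Lambda\subset V[\hbar,\hbar^{-1}]$. Lattices correspond to good filtrations of $V$, and $\Lambda/\hbar\Lambda$ is the associated graded module. A quotient of two lattices is killed by a power of $\hbar$, so the dimension of its support is defined.

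Fix $\Lambda$. Let $\Lambda^\sharp$ be the directed union of the lattices $\Lambda_1\supset\Lambda$ with $\dim(\Lambda_1/\Lambda)<d$.

The module $\Lambda^\sharp/\hbar\Lambda^\sharp\cong\hbar^{-1}\Lambda^\sharp/\Lambda^\sharp$ has no nonzero, finitely generated, graded, $K$-stable submodule of dimension less than $d$. Indeed, such a submodule would be the image of a lattice $\Lambda_2\supset\Lambda$. Since $\Lambda_2\cap\Lambda^\sharp$ is finitely generated, we would have $\dim(\Lambda_2/\Lambda)<d$, and hence $\Lambda_2\subset\Lambda^\sharp$.

The filtration of $V$ defined by $\Lambda^\sharp$ is separated. The intersection of its terms is a submodule of $V$, so it is $0$ or $V$. In the second case $\hbar^{-1}\Lambda\subset\Lambda^\sharp$, contrary to $\dim(\Lambda/\hbar\Lambda)=d$. By admissibility, $V\cong\Lambda^\sharp/\hbar\Lambda^\sharp$ as $K$-modules.

Thus $V(R)$ embeds $K$-equivariantly in the image $Q$ of some $\Lambda_1/\hbar\Lambda_1$. This $Q$ is an equivariant coherent sheaf on the nilpotent cone of $(\mathfrak g/\mathfrak k)^*$, pure of dimension $d$. Its multiplicities are at most those of $V$.

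By purity, sections of $Q$ are determined by their restrictions to the open subset of its support formed by the $d$-dimensional $K^0_{\mathbb C}$-orbits. There we filter $Q$ by powers of the ideal of its support. The subquotients are homogeneous vector bundles, of total rank $\lesssim e(\pi)$.

It remains to treat one such bundle, of rank $p$. A section with $\mathfrak k$-types of norm at most $R$ lifts to a vector-valued function on $K^0_{\mathbb C}$, whose components are matrix coefficients of those types. In coordinates on the big cell, and after multiplication by a character of the torus, each component is a polynomial of degree at most $CR$. Hence a nonzero section cannot vanish to order greater than $CR$ at the base point. The space of these sections injects into a jet space of dimension $\lesssim pR^d$. ∎

## 5. Coherent families

A *family* on $G$ is a collection of invariant eigendistributions $\Theta(\xi)$, $\xi\in\mathfrak h^*$, of infinitesimal character $\xi$, whose numerators are
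$$\sum_{w\in W}c_\Theta(E,w)\,e^{\langle w\xi,x\rangle},\tag{5.1}$$
with coefficients independent of $\xi$. If $\mu$ is a finite linear combination of derivatives at points of $\mathfrak h^*$, we write $\Theta(\mu)$ for the result of applying $\mu$ in the variable $\xi$. For $w\in W$ we put $\Theta^w(\xi)=\Theta(w^{-1}\xi)$.

Let $T$ be a Cartan subgroup, $\Psi$ a positive system of its imaginary roots, and $y\in G_{\mathbb C}$ an element carrying $\mathfrak h$ to $\mathfrak t$. These data determine a *standard family* $S^G_{T,\Psi,y}$, with the following properties.

**(5.2a)** If $y\xi\in i\mathfrak t_{\mathbb R}^*$ is regular and $\Psi$-dominant, then $S^G_{T,\Psi,y}(\xi)=\widehat\beta_{G\cdot y\xi}$.

**(5.2b)** A standard representation attached to $(T,\Psi)$, whose parameter has differential $y\xi$, has character $S^G_{T,\Psi,y}(\xi)$ on the Lie algebra.

**(5.2c)** If $y\xi\in i\mathfrak t_{\mathbb R}^*$ is weakly $\Psi$-dominant and the coefficient $c(E,w)$ of the family is nonzero, then $\operatorname{Re}\langle w\xi,x\rangle\le0$ on $E$.

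The first two statements combine Rossmann's theorem [R1], Harish-Chandra's constancy of the coefficients [HC3, Lemma 32], and the formula for induced characters. The continuation to arbitrary $\xi$ is carried out in [SV1, §§8–9]. The third expresses the temperedness of the distributions in (5.2a), and extends to the walls by continuity.

Let $\mathcal V_G$ be the span of the standard families. It is a finite-dimensional $W$-module.

Now let $s\in i\mathfrak h_{\mathbb R}^*$ have stabilizer $L$. For a Cartan subgroup $T\subset L$ and a positive system $\Psi$ of its imaginary roots in $L$, let $\Psi^s$ consist of $\Psi$ and the imaginary roots of $G$ which are positive on $s$.

**5.3 Proposition.** *The assignment $S^L_{T,\Psi,y}\mapsto S^G_{T,\Psi^s,y}$, for $y\in L_{\mathbb C}$, defines an injective, $W_L$-equivariant linear map $I:\mathcal V_L\to\mathcal V_G$. If $\mu$ is supported at $s$ and $\Theta(\mu)=\sum n_i\widehat\beta_{s+\mathcal O_i}$, with nilpotent $L$-orbits $\mathcal O_i$, then*
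$$(I\Theta)(\mu)=\sum n_i\,\widehat\beta_{G\cdot(s+\mathcal O_i)}.$$

*Proof.* We use Harish-Chandra's descent [Va, Part I]. Let $\mathcal U'\subset i\mathfrak l_{\mathbb R}^*$ consist of the elements $s+\zeta$ for which $\zeta$ has sufficiently small eigenvalues. Then $G\times_L\mathcal U'\to i\mathfrak g_{\mathbb R}^*$ is an open embedding. Moreover, $g\,\mathcal U'$ meets a given compact set only for $g$ in a compact subset of $G/L$. For $\zeta\in\mathcal U'$,
$$\beta_{G\zeta}(f)=P(\zeta)\int_{G/L}\beta_{L\zeta}(f\circ g)\,dg,$$
where $P>0$ is a constant times the absolute value of the Pfaffian of $\zeta$ on $\mathfrak g_{\mathbb R}/\mathfrak l_{\mathbb R}$.

Choose a smaller neighborhood $\mathcal U$ of the same kind, and an invariant cutoff $\chi$, supported in $\mathcal U'$ and equal to 1 on $\mathcal U$. Say that compactly supported smooth functions $f$ on $i\mathfrak g^*_{\mathbb R}$ and $f'$ on $i\mathfrak l^*_{\mathbb R}$ *match* if $\beta_{G\zeta}(f)=\beta_{L\zeta}(f')$ for all $\zeta\in\mathcal U$. Every $f$ has a match, and so does every $f'$. They are given respectively by
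$$f'(\zeta)=\chi(\zeta)P(\zeta)\int_Ga(g)f(g\zeta)\,dg,\qquad f(g\zeta)=P(\zeta)^{-1}\int_La'(gl^{-1})(\chi f')(l\zeta)\,dl.$$
Here $a,a'\in C_c^\infty(G)$, with $\int_La(gl)\,dl=1$ on the relevant compact subset of $G/L$, and $\int_Ga'=1$.

Consider a linear combination $\Theta$ of standard families for $L$, and the same combination $\Theta'$ of the corresponding families for $G$. By [HC1], the function $\xi\mapsto\beta_{G\xi}(f)$ extends smoothly to the closure of each component of the regular set of $i\mathfrak t^*_{\mathbb R}$. Its derivatives are tempered distributions in $f$.

Hence, by (5.2a), for $\mu$ supported at $s$, both $\Theta(\mu)$ and $\Theta'(\mu)$ are Fourier transforms of tempered distributions. These are the same combinations of one-sided derivatives of orbital integrals at $s$, so they agree on matching functions.

It follows that $\Theta(\mu)=0$ if and only if $\Theta'(\mu)=0$. Since families are entire in $\xi$, the map $I$ is well defined and injective. The last assertion follows because $s+\mathcal O_i\subset\mathcal U$. Equivariance is clear from the definition. ∎

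**5.4 Proposition.** *There is a constant $B$ such that the following hold for all $\Theta\in\mathcal V_L$ and $R>0$.*

*(a) For every $\mu$, $\ N((I\Theta)(\mu),1/R)\lesssim\|e^{-s}\Theta(\mu)\|_R$.*

*(b) If $|\lambda-s|\le R$ and $\gamma(L,G;s)\ge BR$, then $N((I\Theta)(\lambda),1/R)\gtrsim\|e^{-s}\Theta(\lambda)\|_R$.*

*Proof.* Let $F(x)$ be the result of applying $\mu$ to $\xi\mapsto e^{\langle\xi-s,x\rangle}$. For a linear form $a$ on $\mathcal V_L$, put
$$g_a(x)=\sum_{w\in W_L}a(\Theta^w)\,F(w^{-1}x).$$
The coefficients in (5.1) for $L$ span $\mathcal V_L^*$, and the corresponding $g_a$ are the $W_L$-translates of the numerators of $e^{-s}\Theta(\mu)$. Therefore, as $a$ runs over any fixed finite spanning set,
$$\max_a\ \sup_{|x|\le1/R}|g_a(x)|\asymp\|e^{-s}\Theta(\mu)\|_R.\tag{5.5}$$

For a chamber $E$ of $G$ and $v\in W$, let $a(E,v)$ be the form $\Theta\mapsto c_{I\Theta}(E,v)$. By equivariance, the numerator of $(I\Theta)(\mu)$ on $E$ is
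$$\sum_{v\in W/W_L}e^{\langle vs,x\rangle}\,g_{a(E,v)}(v^{-1}x).\tag{5.6}$$
By (5.2c), the exponential in each nonzero term has modulus at most 1 on $E$. This proves (a).

Call $(E,v)$ *oscillatory* if $vs$ is purely imaginary on $\mathfrak h_E$. We claim that the oscillatory forms $a(E,v)$ span $\mathcal V_L^*$. Suppose they all annihilate some $\Theta\ne0$. Then $I\Theta\neq0$, and a nonzero derivative of $I\Theta$ at $s$ of lowest order is an invariant eigendistribution. Its exponents on each chamber $E$ are not purely imaginary, and have real part $\le0$ on $E$. On the Cartan subalgebra supplied by (2.2), the same exponents occur on all chambers, so their real parts vanish. This contradiction proves the claim.

To prove (b), rescale to $R=1$ and normalize $\|e^{-s}\Theta(\lambda)\|_1=1$. By the claim and (5.5), there is an oscillatory pair $(E,v)$ for which $g(x)=g_{a(E,v)}(v^{-1}x)$ has supremum $\asymp1$ on the unit ball. Fix a nonzero bump function $\chi\ge0$ supported in $E\cap\{|x|<1/2\}$. Lemma 2.3 and Cauchy's estimates give $\int\chi|g|^2\gtrsim1$.

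Integrate (5.6) against $\chi\,\bar g\,e^{-\langle vs,x\rangle}$. The term indexed by $v$ contributes $\int\chi|g|^2$. One integration by parts bounds the term indexed by any other $v'$ by $O(1/|v's-vs|)$.

An element of $W\setminus W_L$ is a product of reflections fixing its fixed space pointwise, and one of these reflections lies outside $W_L$. Hence $|v's-vs|\gtrsim\gamma(L,G;s)\ge B$. For large $B$ the first term dominates, which proves (b). ∎

## 6. Induction

From now on we assume the hypotheses of 3.5, with $\varepsilon_0$ sufficiently small. Then $L$ is the stabilizer of $s$. For $\Theta\in\mathcal V_L$ and a Levi subgroup $M\supset L$, let $\Theta^M\in\mathcal V_M$ be the image of $\Theta$ under the map 5.3 for the pair $L\subset M$.

**6.1 Lemma.** *There is $\Theta\in\mathcal V_L$ such that $\Theta^G(\lambda)=\theta_\pi$, and such that $\Theta^M(\lambda)$ is a twisted character of $M$ for every Levi subgroup $M\supset L$.*

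*Proof.* We use two standard reductions; see [SpV], [Kn, Chapter XVI] and [KV, Chapters VIII and XI].

1. Normalized induction from a real parabolic subgroup preserves irreducibility if the infinitesimal character has non-real pairing with every coroot of the nilradical.
2. Cohomological induction from a parabolic subalgebra stable under the Cartan involution, with nilradical $\mathfrak u$, shifts the infinitesimal character by $\rho(\mathfrak u)$. If the shifted parameter is positive on the coroots of $\mathfrak u$, the functor is exact and takes irreducible modules to nonzero irreducible modules.

Under these conditions, both functors take standard representations to standard representations attached to the same Cartan subgroup, and Langlands quotients to Langlands quotients. In the second case, the imaginary roots of $\mathfrak u$ are adjoined to $\Psi$.

Let $G_1$ be the centralizer of the split component of $\lambda^0$. Its roots are those for which $\langle\lambda,\alpha^\vee\rangle$ is real. It is a Levi factor of a real parabolic subgroup, with nilradical $\mathfrak n$.

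For a root $\alpha$ of $G_1$ outside $L$, the number $\langle s,\alpha^\vee\rangle$ has modulus at least $A/\varepsilon$. It differs by $O(A)$ from the real number $\langle\lambda,\alpha^\vee\rangle$. So its real part is nonzero and has the sign of $\langle\lambda,\alpha^\vee\rangle$. The compact component of $s$ therefore defines a parabolic subalgebra $\mathfrak l_1+\mathfrak u$ of $\mathfrak g_1$, with $L_1=L\cap G_1$, and $\lambda$ is positive on the coroots of $\mathfrak u$.

Thus $\pi$ is obtained from an irreducible representation $\sigma_1$ of $L_1$, of infinitesimal character $\lambda-\rho(\mathfrak u)$, by cohomological induction followed by real induction. Expanding $\sigma_1$ in standard representations gives
$$e^{\rho(\mathfrak u)}\theta_{\sigma_1}=\sum a_k\,S^{L_1}_{T_k,\Psi_k,y_k}(\lambda).$$
Every imaginary root of $T_k$ in $G$ is a root of $G_1$. We may therefore define $\Theta=\sum a_kS^L_{T_k,\Psi_k,y_k}$, and then $\Theta^G(\lambda)=\theta_\pi$.

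Given $M$, let $\omega$ be half the sum of the roots in the nilradical of a complex parabolic subalgebra with Levi factor $\mathfrak m$. The two linear forms
$$\rho(\mathfrak u)+\rho(\mathfrak n)\qquad\text{and}\qquad\rho(\mathfrak u\cap\mathfrak m)+\rho(\mathfrak n\cap\mathfrak m)+\omega$$
are half sums of roots for two parabolic subalgebras with Levi factor $\mathfrak l_1$. They therefore differ by an algebraic character. Also, $\rho(\mathfrak n)$ and $\rho(\mathfrak n\cap\mathfrak m)$ exponentiate to positive characters of $L_1$. Hence $\rho(\mathfrak u)-\rho(\mathfrak u\cap\mathfrak m)-\omega$ is the differential of a character of $L_1$.

Tensor $\sigma_1$ with this character, and carry out the two inductions inside $M$. The result is an irreducible representation $\sigma_M$ with $e^\omega\theta_{\sigma_M}=\Theta^M(\lambda)$. ∎

Put $\eta=\lambda-s$ and $b_M=n_M-d(\sigma_M)$, where $n_M$ is the number of positive roots of $M$.

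**6.2 Lemma.** *For all $t\in\mathbb C$, the numerators of $\Theta^M(s+t\eta)$ vanish at $0$ to order at least $b_M$.*

*Proof.* Choose a complex number $z$ of modulus 1, with $\operatorname{Re}z>0$, such that $|\operatorname{Re}(z\langle s,\alpha^\vee\rangle)|\gtrsim|\langle s,\alpha^\vee\rangle|$ for all roots $\alpha$. Take real parts with respect to the real span of the weights. Then $\lambda'=\operatorname{Re}(z\lambda)$ and $\operatorname{Re}(zs)$ have the same nonzero signs on the coroots outside $L$.

Let $\zeta$ be an algebraic character of $L_{\mathbb C}$ with those same signs. Let $F$ be the irreducible $M_{\mathbb C}$-module of extremal weight $\zeta$. By (5.1),
$$e^\omega\theta_{\sigma_M\otimes F}=\sum_\kappa\Theta^M(\lambda+\kappa),$$
where $\kappa$ runs over the weights of $F$ with multiplicity.

Suppose $\lambda+\kappa\in W_M(\lambda+\zeta)$. Then $|\lambda'+(\operatorname{Re}z)\kappa|=|\lambda'+(\operatorname{Re}z)\zeta|$. Since $\lambda'$ and $\zeta$ lie in a common closed Weyl chamber, $(\lambda',\kappa)\le(\lambda',\zeta)$. Also $|\kappa|\le|\zeta|$. Both inequalities must therefore be equalities. The first forces $\zeta-\kappa$ to be a sum of roots of $L$, hence orthogonal to $\zeta$. The second then forces $\kappa=\zeta$.

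It follows that $e^{-\omega}\Theta^M(\lambda+\zeta)$ is the character of a direct summand of $\sigma_M\otimes F$. The constituents of this summand have Gelfand–Kirillov dimension at most $d(\sigma_M)$. By 3.2, the numerators of $\Theta^M(\lambda+\zeta)$ vanish to order at least $b_M$.

This is a polynomial condition on $\zeta$, and our characters $\zeta$ are Zariski dense in $(\mathfrak h^*)^{W_L}$. So the condition holds for every $\zeta$ in that space, and in particular for $\lambda+\zeta=t^{-1}s+\eta$. The numerators (5.1) depend only on the pairings $\langle w\xi,x\rangle$, so it holds for $s+t\eta$ when $t\neq0$. Continuity gives the case $t=0$. ∎

Define two functionals on $\mathfrak h^*$ by
$$\mu_0(f)=\frac1{b_L!}\Big(\frac d{dt}\Big)^{b_L}f(s+t\eta)\Big|_{t=0},\qquad\mu(f)=f(\lambda)-\mu_0(f).$$
For $t>0$ we have $\Theta(s+t\eta)(x)=e^{\langle s,x\rangle}\,t^{n_L}\,\Theta(\eta)(tx)$, and $\Theta(\eta)$ is a twist of $\theta_{\sigma_L}$. By (2.4), $\Theta(\mu_0)=e^s\,\widehat w_{\sigma_L}$. Let $m$ be the cycle of 3.5 attached to $\sigma_L$. Proposition 5.3 now gives
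$$\Theta^G(\mu)=\theta_\pi-\widehat m.\tag{6.3}$$
By 6.2, the numerators of $\Theta^M(\mu)$ vanish to order at least $b_M$, for every $M$.

## 7. Passage between scales

For a Levi subgroup $M\supset L$, put
$$D_M=|s-s_M|,\qquad R_M=A/\varepsilon+D_M,\qquad\theta_M=e^{-s_M}\Theta^M(\lambda),\qquad\mathcal E_M=e^{-s_M}\Theta^M(\mu).$$
Then $\theta_M$ is a twisted character, and $\mathcal E_M$ is the error in its approximation by orbits. Both have frequency at most $R_M$, and $1+|\lambda-s_M|\le R_M$. The factor $e^{-s_M}$ has modulus 1 on $\mathfrak m_{\mathbb R}$, so it does not affect $N$.

We take $B$ large enough for 5.4 to apply to all pairs of Levi subgroups, and larger than the norm of every coroot. We also require $\varepsilon_0\le1/B$.

Suppose that $L\subset M'\subset M$, that $R\ge A+D_{M'}$, and that $\gamma(M',M;s)\ge BR$. On any Cartan subalgebra of $L$, the elements $s$ and $s_{M'}$ then have the same signs on the imaginary coroots of $M$ outside $M'$. So $\Theta^M$ is the image of $\Theta^{M'}$ under the map 5.3 attached to $s_{M'}$. Proposition 5.4 gives, for all $R'>0$,
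$$N(\mathcal E_M,1/R')\lesssim\|\mathcal E_{M'}\|_{R'},\qquad N(\theta_M,1/R)\gtrsim\|\theta_{M'}\|_R.\tag{7.1}$$

**7.2 Lemma.** *For $R\ge R_M$, $\ \|\mathcal E_M\|_R\lesssim\varepsilon\,\|\theta_M\|_R$.*

*Proof.* For $M=L$ this follows from 3.2, since $(1+|\eta|)/R\le\varepsilon$. We argue by induction on $\dim M$, and suppose $M\ne L$.

Let $M'$ be maximal among the Levi subgroups satisfying
$$L\subset M'\subsetneq M,\qquad\gamma(M',M;s)\ge B(A+D_{M'}).$$
The group $L$ satisfies these conditions, so $M'$ exists. Write $\gamma=\gamma(M',M;s)$.

By (3.4), there is a larger $M''\subset M$ with $D_{M''}\lesssim\gamma$. If $M''\ne M$, maximality gives $\gamma(M'',M;s)<B(A+D_{M''})\lesssim\gamma$, and we can repeat the step. After at most $\ell$ steps we obtain $D_M\lesssim\gamma$.

In the other direction, $\gamma\lesssim|s_{M'}-s_M|\le D_M$, and $A/\varepsilon\le\gamma(L,M;s)\lesssim D_M$. Hence $R_0=\gamma/B$ satisfies $R_0\asymp R_M$.

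Apply (7.1) at $R_0$, use 2.3 to pass between $R_0$ and $R_M$, and apply the induction hypothesis at $R_M\ge R_{M'}$. This gives
$$\|\mathcal E_M\|_{R_M}\lesssim\|\mathcal E_{M'}\|_{R_M}\lesssim\varepsilon\,\|\theta_{M'}\|_{R_M}\lesssim\varepsilon\,\|\theta_M\|_{R_M}.$$

Now let $R\ge R_M$. By 6.2 and the Schwarz lemma,
$$\|\mathcal E_M\|_R\le(R_M/R)^{b_M}\|\mathcal E_M\|_{R_M}.$$
By the two-sided estimate in 3.2,
$$\|\theta_M\|_R\asymp(R_M/R)^{b_M}\|\theta_M\|_{R_M}.$$
The lemma follows. ∎

*Proof of 3.5.* Let $r\le\varepsilon/A$. Start with $M=L$ and $R=1/r$, so that $R\ge R_M$. If $\gamma(M,G;s)<BR$, enlarge $M$ by (3.4), and multiply $R$ by a constant to restore $R\ge R_M$. After at most $\ell$ steps we have
$$R\ge1/r,\qquad R\asymp1/r,\qquad R\ge R_M,\qquad\gamma(M,G;s)\ge BR.$$
By (6.3), (7.1) for the pair $M\subset G$, and Lemmas 2.3 and 7.2,
$$N(\theta_\pi-\widehat m,r)\lesssim\|\mathcal E_M\|_{1/r}\lesssim\|\mathcal E_M\|_R\lesssim\varepsilon\,\|\theta_M\|_R\lesssim\varepsilon\,N(\theta_\pi,1/R)\le\varepsilon\,N(\theta_\pi,r).\qquad∎$$

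*Proof of 3.3.* By 3.2 and 2.3, the numerators of $c_j\theta_{\pi_j}(h_jx)$ converge locally uniformly along a subsequence, and the limits are not all zero. So these functions converge in $L^1_{\rm loc}$ to some $\theta_\infty\neq0$.

Since the $\nu_j$ are bounded, we may assume that $H$ is fixed and that $h_j\lambda_j\to s_\infty\in i\mathfrak h_{\mathbb R}^*$. Let $L$ be the stabilizer of $s_\infty$, and put
$$s_j=(\lambda_j^0)_L,\qquad A_j=1+|\lambda_j-s_j|,\qquad\varepsilon_j=(h_jA_j)^{1/2}.$$
Then $\varepsilon_j\to0$. For large $j$, Proposition 3.5 applies, in the range $r\le h_j/\varepsilon_j$. Hence $\theta_\infty$ is also the limit of the Fourier transforms of the rescaled and normalized cycles
$$m_j=\sum_ia_{ij}\,\beta_{G\cdot(h_js_j+\mathcal O_i)},\qquad a_{ij}>0.$$
After passing to a subsequence, the $\mathcal O_i$ do not depend on $j$.

The quantities $N(\widehat m_j,1)$ are bounded. Testing against dilates of a positive definite bump function shows that $m_j$ gives mass $O(\rho^n)$ to the ball of radius $\rho\ge1$, uniformly in $j$. The matching of functions in the proof of 5.3 shows that
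$$\beta_{G\cdot(h_js_j+\mathcal O_i)}\longrightarrow\beta_{G\cdot(s_\infty+\mathcal O_i)}$$
on compactly supported smooth functions. Thus the $a_{ij}$ are bounded, and we may assume $a_{ij}\to a_i\ge0$.

The uniform growth bound makes the $m_j$ converge as tempered distributions. Therefore $\theta_\infty=\sum a_i\widehat\beta_{G\cdot(s_\infty+\mathcal O_i)}$. These orbits lie in one complex orbit, and discarding the terms with $a_i=0$ gives (1.4). ∎
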